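# Prescribing monodromy: Complex structures on manifolds fibred by tori

Claude

*Autonomous unpublished manuscript*

## 0 Introduction

A basic problem in complex geometry is to decide which closed manifolds carry a complex structure. An almost complex structure is necessary. In real dimension four it is not sufficient, even for torus bundles over a torus [Y1]. In higher dimensions no further obstruction is known, and Problem 52 of Yau's list [Y2] asks for a proof that there is none. The question has resisted even for very simple manifolds, such as $S^2\times S^4$ (a problem usually attributed to Calabi [Ca]), $S^4\times\mathbb T^2$, and nilmanifolds without invariant complex structure.

An apparently unrelated idea appears in the work of Okonek and Teleman on virtual fundamental classes [OT]. They study $\bar\partial$ on a Riemann surface in a Sobolev topology so weak that sections with simple poles belong to its domain and Dirac masses belong to its target. Finitely many Dirac masses then absorb the cokernel. We use the same mechanism to absorb the whole failure of a bundle of linear complex structures to be holomorphic. The outcome is the following principle:

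*For a fibration over a surface by tori of even real dimension at least four, integrability imposes no global condition.*

Let $\Sigma$ be a compact connected Riemann surface, $S\subset\Sigma$ a finite set, and $\mathbb L$ a local system of oriented lattices of rank $2k$ on $\Sigma\setminus S$. Suppose that the monodromy around each point of $S$ is *elementary* (Definition 1.1). Fill in the torus bundle $\mathbb L_{\mathbb R}/\mathbb L$ with the standard singular fibres, and reglue one smooth fibre using a lattice vector $\eta$. This gives a closed smooth manifold $M(\mathbb L,\eta)$ of dimension $2k+2$ (section 2.1).

**Theorem 0.1** (existence theorem) *If $k\ge2$, then $M(\mathbb L,\eta)$ is diffeomorphic to a compact complex manifold $X$ with a holomorphic map $f:X\to\Sigma$ whose fibres over $\Sigma\setminus S$ are complex tori.*

The global monodromy is arbitrary, so the construction of complex manifolds of this type becomes a matter of multiplying integer matrices. We obtain:

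**Theorem 0.2** *The following manifolds admit complex structures.*

1. *Every bundle of tori $\mathbb T^{2k}$, $k\ge 2$, over a closed oriented surface, with orientation preserving affine transition maps. In particular, every nilmanifold of even dimension $\ge6$ whose Lie algebra has a rational abelian ideal of codimension two.*
2. *Every product $Y\times S^{2p+1}\times S^{2q+1}$ with $p,q\ge0$, where $Y$ is a closed simply connected smooth 4-manifold which is either not spin, or spin with $2\chi(Y)\ge3|\sigma(Y)|$.*
3. *The manifolds $S^2\times S^4$ and $S^6$.*

The first statement covers the model filiform nilmanifolds, which have no invariant complex structure [GR]. The second covers $S^4\times\mathbb T^2$, $S^4\times S^3\times S^3$ and $(\mathbb{CP}^2\#\mathbb{CP}^2)\times\mathbb T^2$. The third settles Yau's problem for products of two spheres:

**Corollary 0.3** *A product of two spheres admits a complex structure if and only if it admits an almost complex structure.*

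Families of tori parametrized by twistor lines go back to Blanchard [Bl], Calabi [Ca] and Sommese [So]. The closest earlier result is the complex structure on $S^6$ announced by Alpöge [Al], which comes from one explicit family of two-dimensional tori. We claim no priority for $S^6$. The idea of fibring it by tori, with one toric fibre of Euler number two, belongs to that work. Work following [Al] may also overlap with individual examples above, but we know of no earlier general existence theorem of this kind. The case of $S^6$ conflicts with [CDP]; see Remark 5.4.

*Yau's problem in general is not settled here.* For instance, we say nothing about $(K3\#K3)\times\mathbb T^2$, or about nilmanifolds without an ideal as above.

The proof of Theorem 0.1 runs as follows. We need a holomorphic period map with prescribed monodromy, and a smooth one exists for topological reasons. We approximate its $\bar\partial$-derivative, in a weak topology, by a sum of many small Dirac masses, and realize each mass by a simple pole. At such a pole the period map runs once around a conic in a Grassmannian. For $k\ge2$ these conics can be chosen inside the period domain, so the tori do not degenerate and *the underlying manifold does not change*.

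Solving an equation by inserting many small bubbles is a method of Taubes [T] and Donaldson [D2]. Gournay [Go] applied it to holomorphic curves, and approximation theorems for projective rationally connected fibrations appear in [DGX] and [Wu]. Our period domain is not compact, and we give a complete proof of the statement we need.

## 1 Degenerating tori as toric quotients

Let $\Lambda$ be an oriented lattice of rank $2k$. Let $\mathcal D$ be the set of $k$-dimensional subspaces $F\subset\Lambda_{\mathbb C}$ for which $\Lambda_{\mathbb R}\to\Lambda_{\mathbb C}/F$ is an orientation preserving isomorphism. It is open in the Grassmannian. It is homotopy equivalent to $SO(2k)/U(k)$, hence connected and simply connected.

Let $\mathbb L$ be a local system of such lattices on a Riemann surface. A holomorphic subbundle $F\subset\mathbb L\otimes\mathcal O$ with values in $\mathcal D$ makes
$$\mathbb L_{\mathbb R}/\mathbb L\simeq\big((\mathbb L\otimes\mathcal O)/F\big)/\mathbb L$$
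a holomorphic family of complex tori.

**Definition 1.1** *An automorphism $T=1+N$ of $\Lambda$ is elementary of rank $d$, where $1\le d\le k$, if $\Lambda$ has a positive basis $(a_1,b_1,\dots,a_k,b_k)$ with*
$$Na_j=0\ \text{ for all } j,\qquad Nb_j=a_j\ \ (j\le d),\qquad Nb_j=0\ \ (j>d).$$
*Such a basis is called adapted.*

For $k\ge2$, every transvection $x\mapsto x+\phi(x)u$ with $u,\phi$ primitive and $\phi(u)=0$ is elementary of rank one: the orientation can be corrected by changing the sign of $b_k$.

Let $\Delta$ be the unit disc, and consider the local system on $\Delta^*$ with monodromy $T$. Let $I_d$ be the projection of $\mathbb C^k$ onto the first $d$ coordinates. For a holomorphic $k\times k$ matrix function $h$ on $\Delta$ with $\|h-iI\|<1$, put
$$\tau(t)=\frac{\log t}{2\pi i}I_d+h(t).$$
The real matrix $\operatorname{Im}\tau$ has positive definite symmetric part. Hence the kernel of
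$$\sum_j(\alpha_ja_j+\beta_jb_j)\mapsto\alpha+\tau(t)\beta\in\mathbb C^k \tag{1}$$
lies in $\mathcal D$.

We fill in this family of tori by Mumford's construction [Mu]. The hyperplanes $x_j\in\mathbb Z$ and $x_j-x_l\in\mathbb Z$ cut $\mathbb R^d\subset\mathbb R^k$ into unimodular simplices. The cones over these simplices, placed at height one in $\mathbb R^k\times\mathbb R$, define a smooth toric variety with torus coordinates $(w,t)\in(\mathbb C^*)^k\times\mathbb C^*$. Let $\mathcal T$ be its open subset $|t|<1$. The triangulation is periodic, so
$$m\cdot(w,t)=\big(t^{I_dm}e^{2\pi i\,h(t)m}\,w,\ t\big),\qquad m\in\mathbb Z^k,$$
extends to an action of $\mathbb Z^k$ on $\mathcal T$.

**Lemma 1.2**

*i) The action is free and properly discontinuous, and $X_h:=\mathcal T/\mathbb Z^k$ is proper over $\Delta$. Over $\Delta^*$ it is the family of tori defined by (1). If $h$ depends smoothly on a real parameter, the $X_h$ form a smooth family, proper over the product of $\Delta$ with the parameter interval.*

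*ii) The central fibre is reduced, and its singular locus has codimension two in $X_h$. Its smooth part is connected, meets the closure of the zero section, and has first homology $\ker N$. Its Euler number is $k!$ if $d=k$, and $0$ otherwise.*

*iii) Translations by elements of $(\ker N)_{\mathbb R}$ extend holomorphically to $X_h$. The form $dt\wedge\bigwedge_j dw_j/w_j$ trivializes the canonical bundle.*

**Proof:** i) For $t\neq0$ define $\ell\in\mathbb R^k$ by
$$\ell_j=\frac{\log|w_j|}{\log|t|}\quad(j\le d),\qquad \ell_j=-\frac{\log|w_j|}{2\pi}\quad(j>d).$$
The chart of a simplex with vertices $v_0,\dots,v_d$ has coordinates $z_0,\dots,z_d,w_{d+1},\dots,w_k$, and there
$$t=z_0\cdots z_d,\qquad (\ell_1,\dots,\ell_d)=\sum_j\frac{\log|z_j|}{\log|t|}\,v_j .$$
So $\ell$ is bounded on relatively compact subsets of $\mathcal T$. Conversely, the sets $\{|\ell|\le c,\ 0<|t|\le r\}$ with $r<1$ are relatively compact, because $(\ell_1,\dots,\ell_d)$ lies in the simplex exactly when all $|z_j|\le1$.

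We have $\ell(m\cdot y)=\ell(y)+L(t)m$, where $L(t)$ is $\operatorname{Im}\tau(t)$ with its first $d$ rows divided by $-\log|t|/2\pi$. This invertible matrix extends continuously to $t=0$. There it is block triangular, with diagonal blocks the identity and the lower right block of $\operatorname{Im}h(0)$. Thus $L^{\pm1}$ is bounded on $|t|\le r$.

If a relatively compact open set meets its translate by $m$, it does so at a point with $t\ne0$, and this bounds $m$. So the action is properly discontinuous. It is free because $\mathbb Z^k$ is torsion free. Every point with $0<|t|\le r$ has a translate in a fixed compact set, and properness follows by density. All these bounds are locally uniform in $h$. The identification over $\Delta^*$ is $w=e^{2\pi i(\alpha+\tau\beta)}$.

ii) The group permutes the vertices transitively. So the smooth part of the central fibre is the quotient of one orbit $(\mathbb C^*)^k$ by $\{m: I_dm=0\}$. Its fundamental group is spanned by the $a_j$ and the $b_j$ with $j>d$. Only zero-dimensional orbits contribute to the Euler number. They exist only for $d=k$, and then there are $k!$ of them up to translation.

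iii) These translations are multiplications by elements of $(\mathbb C^*)^k$ which depend holomorphically on $t\in\Delta$. The form is invariant, and in each chart it equals $\pm\, dz_0\wedge\dots\wedge dz_d\wedge\bigwedge_{j>d}dw_j/w_j$. ∎

## 2 Torus fibrations and their topological invariants

### 2.1 The manifolds $M(\mathbb L,\eta)$

Let $\Sigma$, $S$, $\mathbb L$ be as in the introduction. Choose a point $s_0\notin S$ and a vector $\eta\in\mathbb L_{s_0}$. Choose unit coordinate discs $\Delta_s$, with disjoint closures, around the points of $S\cup\{s_0\}$. Choose an adapted basis at each point of $S$.

Start with the smooth torus bundle $J=\mathbb L_{\mathbb R}/\mathbb L$ over $\Sigma\setminus(S\cup\{s_0\})$. Over each $\Delta_s$ with $s\in S$, glue in $X_h$ with $h\equiv iI$, using (1). Over $\Delta_{s_0}$, glue in $\mathbb L_{\mathbb R}/\mathbb L$ by the translation $\frac{\arg t}{2\pi}\eta$.

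The result is the closed oriented manifold $M=M(\mathbb L,\eta)$. Everything below holds for any of these choices. The Euler number of $M$ is the sum of those of its singular fibres.

### 2.2 Fundamental group and second homology

Suppose that $\Sigma=S^2$. Then $\mathbb L$ is given by a word of elementary automorphisms $T_j=1+N_j$ of ranks $d_j$ with $T_1\cdots T_n=1$, and every such word occurs. Let $G$ be the group they generate. We write $\Lambda^G$ for its invariants and $\Lambda_G=\Lambda/\sum N_j\Lambda$ for its coinvariants.

**Lemma 2.1** *One has $\pi_1(M)=\Lambda_G/\langle\eta\rangle$. Suppose moreover that:*

*a) the images of the transposes ${}^tN_j$ span a direct summand of $\Lambda^\vee$, of rank $r$;*

*b) $\sum d_j=r+\operatorname{rk}\sum N_j\Lambda$;*

*c) $(\wedge^2\Lambda)_G$ is spanned by $\eta\wedge\Lambda^G$.*

*Then the degree over $\Sigma$ identifies $H_2(M,\mathbb Z)$ with $\{m\in\mathbb Z:\ m\eta=0\text{ in }\Lambda_G\}$.*

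**Proof:** Removing the singular loci of the fibres, which have real codimension four, changes neither $\pi_1$ nor $H_2$. What remains is the union of $J$ with $n+1$ disjoint connected smooth submanifolds of codimension two. Their first homology groups are $\ker N_j$, where $N_0:=0$.

Let $\gamma_0,\dots,\gamma_n$ be the loops around the punctures, lifted to the zero section. The meridians of these submanifolds are $\gamma_0\eta,\gamma_1,\dots,\gamma_n$. Killing them in $\pi_1(J)=\Lambda\rtimes\langle\gamma_1,\dots,\gamma_n\rangle$ gives the first statement.

The Gysin sequence reads
$$\bigoplus_{j=0}^n\ker N_j\xrightarrow{\ \partial\ }H_2(J)\to H_2(M)\to\mathbb Z^{n+1}\to H_1(J).$$
The kernel of the last map consists of the vectors $(m,\dots,m)$ with $m\eta=0$ in $\Lambda_G$. So it suffices to show that $\partial$ is surjective.

For $\lambda\in\ker N_j$, let $\gamma_j\times\lambda$ be the torus swept out by $\gamma_j$ under translation by $\mathbb R\lambda$. By Lemma 1.2 iii), $\partial\lambda=\gamma_j\times\lambda$ for $j\ge1$. For $j=0$ we have $\partial\lambda=\gamma_0\times\lambda+\eta\wedge\lambda$.

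The base of $J$ retracts onto a wedge of $n$ circles, so there is an exact sequence
$$0\to(\wedge^2\Lambda)_G\to H_2(J)\to\Big\{(\lambda_j)\in\Lambda^n:\ \sum N_j\lambda_j=0\Big\}\to0.$$
Modulo the images of $\ker N_1,\dots,\ker N_n$, the right hand group becomes $K=\ker(\bigoplus N_j\Lambda\to\Lambda)$. Up to sign, $\ker N_0=\Lambda$ maps to $K$ by
$$\lambda\mapsto(N_jT_{j+1}\cdots T_n\lambda)_{1\le j\le n}.$$
If this vector vanishes modulo a prime $p$, then descending induction on $j$ shows that $\lambda$ is $G$-invariant modulo $p$. By a), $\lambda\in\Lambda^G+p\Lambda$. The image is therefore saturated of rank $r$, and it equals $K$ by b).

Hence $\operatorname{coker}\partial$ is generated by $(\wedge^2\Lambda)_G$. For $v\in\Lambda^G$, the cycle $\sum_{j=0}^n\gamma_j\times v$ bounds the orbit of the zero section under $\mathbb Rv$. So $\eta\wedge v\in\operatorname{im}\partial$, and c) completes the proof. ∎

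For a transvection $x\mapsto x+\phi(x)u$, the relations imposed on $\wedge^2\Lambda$ are $u\wedge\ker\phi=0$. This makes c) easy to check.

## 3 An existence theorem for period maps

From now on $k\ge2$.

### 3.1 Conics in the period domain

**Lemma 3.1** *Let $F\in\mathcal D$. The space $\operatorname{Hom}(F,\Lambda_{\mathbb C}/F)$ is spanned by maps induced by endomorphisms $R$ of $\Lambda_{\mathbb C}$ with the following properties:*

*i) $R^2=0$;*

*ii) the subspaces $(1+\zeta R)F'$, for all $\zeta\in\mathbb C$ and all $F'$ near $F$, lie in one compact subset of $\mathcal D$.*

**Proof:** Choose a basis $f_1,\dots,f_k$ of $F$ and set
$$Rf_1=\bar f_2,\qquad Rf_2=-\bar f_1,\qquad Rf_j=0\ \ (j\ge3),\qquad R\bar F=0.$$
Then $R^2=0$, and $F$ is transverse to $\ker R$. Every $F'$ near $F$ has a basis $(f'_j)$ close to $(f_j)$ with $f'_j\in\ker R$ for $j\ge3$. Consider the vectors
$$\zeta_0f_1'+\zeta_1Rf_1',\qquad \zeta_0f_2'+\zeta_1Rf_2',\qquad f_3',\dots,f_k' ,$$
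where $|\zeta_0|^2+|\zeta_1|^2=1$. For $\zeta_0\ne0$ they span $(1+\frac{\zeta_1}{\zeta_0}R)F'$.

For $F'=F$, these vectors and their conjugates form a basis of $\Lambda_{\mathbb C}$, with determinant $\pm(|\zeta_0|^2+|\zeta_1|^2)^2$ relative to $(f_j,\bar f_j)$. By compactness they still form a basis for $F'$ near $F$. The orientation is constant by connectedness. This proves ii).

As the basis varies, the maps $R|_F$ span a nonzero $GL(F)$-invariant complex subspace of $F^\vee\otimes\bar F$. The complexified Lie algebra of the real group $GL(F)$ acts independently on the two factors. So this representation is irreducible, and the span is the whole space. ∎

### 3.2 Dirac masses and simple poles

Let $\mathcal V$ be a holomorphic bundle of rank $2k$ on $\Sigma$, and let $\Omega\subset\Sigma$ be a non-empty open set. Suppose that $\mathcal V=\mathbb L\otimes\mathcal O$ near $\bar\Omega$. Let $F_0\subset\mathcal V$ be a smooth subbundle of rank $k$ which takes values in $\mathcal D$ over $\bar\Omega$ and is holomorphic outside a compact subset of $\Omega$. We fix metrics on $\Sigma$ and $\mathcal V$.

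Call a pair $(U,R)$ *good* if $U\Subset\Omega$ is a disc, $R$ is a flat endomorphism over $U$ with $R^2=0$, and the following holds in a flat trivialization. There are $\delta>0$ and a compact subset of $\mathcal D$ which contains $(1+\zeta R)F'$ whenever $\zeta\in\mathbb C$, $z\in U$ and $\operatorname{dist}(F',F_0(z))<\delta$.

Given good pairs $(U_j,R_j)$, $1\le j\le m$, and $(0,1)$-forms $\rho_j$ supported in fixed compact sets $K_j\subset U_j$, put
$$B(\rho)=\sum_j\rho_jR_j.$$
By Lemma 3.1 and a partition of unity, every $(0,1)$-form with values in $\operatorname{Hom}(F_0,\mathcal V/F_0)$ and compact support in $\Omega$ is induced by some $B(\rho)$.

**Lemma 3.2** *For large $n$ there are smooth forms $B_n(\rho)\in A^{0,1}(\operatorname{End}\mathcal V)$, linear in $\rho$, with the following properties.*

*i) $\|B_n(\rho)\|_\infty\le c\|\rho\|_\infty$ with $c$ independent of $n$, and $B_n(\rho)\to B(\rho)$ weakly in $L^4$.*

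*ii) There is $\delta_0>0$, independent of $n$ and $\rho$, such that the following holds. Let $F'$ be a subbundle which is holomorphic for $\bar\partial+B_n(\rho)$ and uniformly $\delta_0$-close to $F_0$. Then there is a holomorphic subbundle $F\subset\mathcal V$ which equals $F'$ outside $\Omega$ and takes values in $\mathcal D$ over $\bar\Omega$.*

**Proof:** Triangulate $\Sigma$ so that each closed triangle lies in a coordinate chart. In each open triangle take all squares $Q$ of the coordinate grid of mesh $1/n$ which it contains. The area not covered by these squares tends to $0$.

In each $Q$ choose $m$ disjoint discs of radius $1/(4mn)$, with centres $z_{Q,j}$. Choose cut-off functions $\chi_{Q,j}$ supported in these discs, equal to $1$ near the centres, with gradients $O(n)$. We take them to be translates and dilates of one fixed function. Write $\rho_j=r_j\,d\bar z$ and put
$$\varepsilon_{Q,j}=-\frac1\pi\int_Qr_j\,dx\,dy,\qquad B_n(\rho)=\sum_{Q,j}\varepsilon_{Q,j}\,\frac{\bar\partial\chi_{Q,j}}{z-z_{Q,j}}\,R_j .$$
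Only squares meeting $K_j$ contribute, and these lie in $U_j$ for large $n$.

Each term differs from a Dirac mass at $z_{Q,j}$ by the $\bar\partial$-derivative of a function with a simple pole. Indeed, as distributions,
$$\partial_{\bar z}\Big(\frac{\chi}{z-z_0}\Big)=\pi\delta_{z_0}+\frac{\partial_{\bar z}\chi}{z-z_0}.$$
The last summand therefore has integral $-\pi$. So the coefficient of $R_j$ in $B_n(\rho)$ has the same integral over $Q$ as $r_j$. It is bounded by a constant times $n^{-2}\|\rho\|_\infty\cdot n^2$. This proves i).

For ii), define away from the centres
$$g=1+\sum_{Q,j}\varepsilon_{Q,j}\frac{\chi_{Q,j}}{z-z_{Q,j}}R_j .$$
The discs are disjoint and $R_j^2=0$, so $g$ is invertible and $g^{-1}\bar\partial g=B_n(\rho)$. Hence $F=gF'$ is holomorphic away from the centres. Near a centre, $F'$ is holomorphic and $g$ is meromorphic, so $F$ extends as a holomorphic subbundle.

On a punctured disc we have $F(z)=(1+\zeta(z)R_j)F'(z)$. For small $\delta_0$ this stays in a compact subset of $\mathcal D$, because $(U_j,R_j)$ is good. So the value at the centre also lies in $\mathcal D$. Outside the discs $F=F'$, which takes values in $\mathcal D$ over the compact set $\bar\Omega$ if $\delta_0$ is small. ∎

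**Theorem 3.3** *There are holomorphic subbundles $F\subset\mathcal V$ which take values in $\mathcal D$ over $\bar\Omega$ and are arbitrarily close to $F_0$, uniformly on $\Sigma\setminus\Omega$.*

**Proof:** Choose a smooth splitting $\mathcal V=F_0\oplus E_0$, and write endomorphisms in block form. The lower left block of $\bar\partial$ has compact support in $\Omega$. So we can choose $\rho^0$ such that
$$\bar\partial+B(\rho^0)=\begin{pmatrix}\bar\partial_1&\beta\\0&\bar\partial_2\end{pmatrix}.$$
Let $D$ be the induced Cauchy–Riemann operator on $\operatorname{Hom}(F_0,E_0)$. By Serre duality and the identity theorem, its cokernel is spanned by forms with compact support in $\Omega$. After adding finitely many good pairs, we find a finite dimensional space $C$ of tuples $\rho$ such that
$$L^4_1\oplus C\to L^4,\qquad(\mu,c)\mapsto D\mu+B(c)_{21}$$
is surjective. Let $P$ be a bounded right inverse. As a map $L^4\to\mathcal C^0\oplus C$, it is compact.

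For a form $W$ put
$$\Phi(W,\mu)=W_{21}+W_{22}\mu-\mu W_{11}-\mu W_{12}\mu .$$
The graph of $\mu:F_0\to E_0$ is holomorphic for $\bar\partial+B(\rho^0)+W$ if and only if
$$D\mu+\Phi(W,\mu)=\mu\beta\mu.$$
We take $W=B(c)+W_n(c)$, where $W_n(c):=B_n(\rho^0+c)-B(\rho^0+c)$. The operator is then $\bar\partial+B_n(\rho^0+c)$, and the equation becomes
$$D\mu+B(c)_{21}=q(\mu,c)-\Phi(W_n(c),\mu), \tag{2}$$
where
$$q(\mu,c):=\mu\beta\mu+B(c)_{21}-\Phi(B(c),\mu).$$

Every term of $q$ is at least quadratic in $(\mu,c)$. Fix $\delta>0$ so small that $Pq$ maps the closed $\delta$-ball of $\mathcal C^0\oplus C$ into the $\delta/2$-ball.

By Lemma 3.2 i), the right hand side of (2) is bounded in $L^\infty$ on the $\delta$-ball, independently of $n$. Hence the continuous maps
$$\Psi_n(\mu,c)=P\big(q(\mu,c)-\Phi(W_n(c),\mu)\big)$$
send this ball into a fixed ball $\mathcal B$ of $L^4_1\oplus C$. Let $\mathcal K$ be the closure in $\mathcal C^0\oplus C$ of the intersection of $\mathcal B$ with the $\delta$-ball. It is compact and convex.

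We claim that $P\Phi(W_n(c),\mu)\to0$ in $\mathcal C^0\oplus C$, uniformly on $\mathcal K$. By compactness it suffices to check this along convergent sequences $(\mu_n,c_n)$ in $\mathcal K$. Along such a sequence $W_n(c_n)$ is bounded and tends weakly to $0$, while $\mu_n$ converges uniformly. So $\Phi(W_n(c_n),\mu_n)$ tends weakly to $0$ in $L^4$, and the claim follows from the compactness of $P$.

Thus $\Psi_n(\mathcal K)\subset\mathcal K$ for large $n$. Schauder's theorem gives a fixed point, which solves (2). By elliptic regularity $\mu$ is smooth, and $\|\mu\|_\infty\le\delta$. Since $\delta$ can be taken arbitrarily small, Lemma 3.2 ii) applies to the graph of $\mu$. ∎

## 4 Complex geometric description of the total spaces

**Proof of Theorem 0.1:** Extend $\mathbb L\otimes\mathcal O$ to a holomorphic bundle $\mathcal V$ on $\Sigma$, using near each $s\in S$ the single-valued frame
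$$a_j,\qquad b_j-\frac{\log t}{2\pi i}Nb_j .$$
In this frame the map (1) has matrix $(I,h)$. So the holomorphic subbundles of $\mathcal V|_{\Delta_s}$ close to $\ker(I,iI)$ are exactly the kernels of (1) with $h$ close to $iI$.

Put $F_0=\ker(I,iI)$ near each $\bar\Delta_s$, $s\in S$. Since $\mathcal D$ is connected and simply connected, $F_0$ extends to a smooth subbundle with values in $\mathcal D$ over $\Sigma\setminus S$.

Apply Theorem 3.3 with $\Omega=\Sigma\setminus\bigcup_{s\in S}\bar\Delta_s$. We obtain a holomorphic subbundle $F$, given over each $\Delta_s$ by a function $h_s$ with $\|h_s-iI\|<1$. It takes values in $\mathcal D$ over all of $\Sigma\setminus S$, so it makes $J$ a holomorphic family of complex tori.

Glue in the manifolds $X_{h_s}$ by (1). Over $\Delta_{s_0}$, reglue by the holomorphic translation $\frac{\log t}{2\pi i}\eta$, which is single-valued modulo $\mathbb L$. This gives a compact complex manifold $X$ with a holomorphic map $f:X\to\Sigma$.

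It remains to compare $X$ with $M$. Under $\mathcal V/F\simeq\mathbb L_{\mathbb R}$, the last translation equals $\frac{\arg t}{2\pi}\eta+\xi(t)$, with $\xi$ a single-valued smooth section of $\mathbb L_{\mathbb R}$ over $\Delta_{s_0}^*$. For $u\in[0,1]$, repeat the smooth construction of section 2.1 with the functions $(1-u)iI+uh_s$ and the translation $\frac{\arg t}{2\pi}\eta+u\xi$.

By Lemma 1.2 i), the resulting manifolds are the fibres of a proper submersion onto $[0,1]$. The fibres over $0$ and $1$ are $M$ and $X$. They are diffeomorphic by Ehresmann's theorem. ∎

We record two properties of this construction.

**Proposition 4.1**

*i) Let $\Lambda_2$ be a lattice of global sections of $\mathbb L$. The torus $(\Lambda_2)_{\mathbb R}/\Lambda_2$ acts on $X$ by biholomorphisms, and the diffeomorphism $M\simeq X$ can be chosen equivariant.*

*ii) Let $\Sigma=S^2$. Lift each $T_j$ to the double cover of $SL(\Lambda_{\mathbb R})$ along the path $\exp(uN_j)$, $0\le u\le 1$. If the product of the lifts is $1$, then $M$ is spin.*

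**Proof:** i) The translations commute with all gluing maps and extend by Lemma 1.2 iii). They act on the whole family over $[0,1]$, so we can use an invariant Ehresmann connection.

ii) By Lemma 1.2 iii),
$$K_X=f^*\big(K_\Sigma\otimes\det(\mathcal V/F)^\vee\big),$$
so $w_2(X)=f^*w_2(\mathcal V/F)$.

Outside $S$, the real bundle underlying $\mathcal V/F$ is $\mathbb L_{\mathbb R}$. On the circle $|t|=1/2$, the map (1) sends the frame $\exp(-\frac{\arg t}{2\pi}N)(a_j,b_j)$ to the columns of
$$\Big(I,\ \tfrac{i\log2}{2\pi}I_d+h(t)\Big).$$
These form a real frame over the whole disc $|t|\le1/2$. Hence the clutching loop of $\mathcal V/F$ is the concatenation of the paths $\exp(uN_j)$, up to orientation. It is contractible by hypothesis. ∎

## 5 Identifying the underlying manifolds

### 5.1 Torus bundles

**Proof of Theorem 0.2, 1:** An affine torus bundle over a closed surface has a section outside one point $s_0$. Its clutching function around $s_0$ is then a loop of translations, homotopic to $\frac{\arg t}{2\pi}\eta$ for some $\eta$. So its total space is $M(\mathbb L,\eta)$ with $S=\emptyset$.

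A rational abelian ideal of codimension two exhibits a nilmanifold as such a bundle over $\mathbb T^2$. The monodromy is unipotent, so it preserves the orientation. ∎

For the model filiform algebra, with brackets $[x_1,x_j]=x_{j+1}$ for $2\le j<2n$ and $n\ge3$, the commutator ideal is abelian of codimension two. It is rational for every lattice.

### 5.2 Products with a four-manifold

Put
$$P=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad Q=\begin{pmatrix}1&0\\-1&1\end{pmatrix},$$
so that $(PQ)^6=1$. Take a word in $P^{\pm1},Q^{\pm1}$ with product $1$, and a vector $\eta\in\mathbb Z^2$. Each letter has a basis $(a_1,b_1)$ as in Definition 1.1. This basis is positive for $P$ and $Q$, and negative for their inverses.

The construction of section 2.1 with $k=1$ still makes sense. It gives an oriented 4-manifold $Y_0$ with an achiral elliptic Lefschetz fibration over $S^2$. Its fundamental group is given by Lemma 2.1. If the word has $n_+$ positive and $n_-$ negative letters, then by [Ma]
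$$\chi(Y_0)=n_++n_-,\qquad\sigma(Y_0)=-\tfrac23(n_+-n_-).$$

**Proposition 5.1** *The manifold $Y_0\times\mathbb T^2$ has a complex structure invariant under $\mathbb T^2$. If $n_+,n_->0$, the same holds for $(Y_0\#\,a\,\mathbb{CP}^2\#\,b\,\overline{\mathbb{CP}}{}^2)\times\mathbb T^2$ for all $a,b\ge0$.*

**Proof:** Let $\Lambda=\mathbb Z^2\oplus\Lambda_2$, where $\Lambda_2$ is oriented of rank two and has trivial monodromy. For each letter choose a basis $(a_2,b_2)$ of $\Lambda_2$ with the same sign as $(a_1,b_1)$. Then $(a_1,b_1,a_2,b_2)$ is adapted, *for negative letters as well as positive ones*.

For $h\equiv iI$ the local models are products, so $M(\mathbb L,\eta)=Y_0\times\mathbb T^2$. Theorem 0.1 and Proposition 4.1 i) give the first statement.

The singular locus of a singular fibre of $X$ is the elliptic curve $\mathbb C^*/\langle e^{2\pi ih_{22}(0)}\rangle$. It is an orbit of $\mathbb T^2$, with complex orientation $(a_2,b_2)$. Its complex normal bundle is equivariantly trivial. This bundle induces the orientation of $Y_0$ for a positive letter, and the opposite orientation for a negative one.

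Blowing up this curve therefore replaces $Y_0\times\mathbb T^2$, equivariantly, by $(Y_0\#\overline{\mathbb{CP}}{}^2)\times\mathbb T^2$ in the first case and by $(Y_0\#\mathbb{CP}^2)\times\mathbb T^2$ in the second. The exceptional divisor meets the proper transform of the fibre in holomorphic orbits with the same orientation, so the operation can be repeated. ∎

**Proof of Theorem 0.2, 2:** We first find a simply connected $Y'$, with the intersection form of $Y$ up to sign, such that $X'=Y'\times\mathbb T^2$ has an invariant complex structure.

The word $(P,P^{-1})$ with $\eta=(0,1)$ gives a simply connected $Y_0$ with $\chi=2$. This settles the case $b_2(Y)=0$.

If $Y$ is not spin, its form is diagonal. This follows from the classification of indefinite forms and from Donaldson's theorem [D1]. So we may take $Y'=Y_0\#\,a\,\mathbb{CP}^2\#\,b\,\overline{\mathbb{CP}}{}^2$.

Suppose that $Y$ is spin with $b_2>0$. By Rokhlin's theorem $|\sigma(Y)|=16a$, and by hypothesis $\chi(Y)=24a+2m$ with $m\ge0$. Take $\eta=0$ and the word $(PQ)^{12a}$ followed by $m$ pairs $(P,P^{-1})$ or $(Q,Q^{-1})$. If $a=0$, then $m\ge2$, and we use pairs of both kinds.

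The resulting manifold $Y'$ is simply connected, with $\chi=24a+2m$ and $\sigma=-16a$. It is spin by Proposition 4.1 ii): the lifts of each pair cancel, and the lift of $(PQ)^{12a}$ is the square of an element of order at most two. Indefinite even unimodular forms are determined by rank and signature, so $Y'$ is as required.

Since $X'$ is compact, the action of $\mathbb T^2$ extends to a holomorphic action of $(\mathbb C^*)^2$. The complex manifold
$$\big(X'\times(\mathbb C^{p+1}\setminus0)\times(\mathbb C^{q+1}\setminus0)\big)/(\mathbb C^*)^2$$
is diffeomorphic to
$$(X'\times S^{2p+1}\times S^{2q+1})/\mathbb T^2=Y'\times S^{2p+1}\times S^{2q+1}.$$

Finally, $Y$ and $Y'$ are h-cobordant [W1]. Multiply the h-cobordism by $S^{2p+1}\times S^{2q+1}$. The result has dimension at least seven and free abelian fundamental group, so its Whitehead group vanishes. By the s-cobordism theorem it is a product. ∎

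### 5.3 Spheres and their products

Let $\Lambda$ have basis $e_1,\dots,e_4$, and orient it by $(e_1,e_3,e_2,e_4)$. Write $e_{jl}=e_j\wedge e_l$ and $E_{jl}=1+e_j\otimes e_l^\vee$. Put
$$A=E_{13}E_{24},\qquad A'=E_{32}E_{41}^{-1}.$$
Both are elementary of rank two. Adapted bases are $(e_1,e_3,e_2,e_4)$ and $(e_3,e_2,-e_4,e_1)$ respectively. In each product the two factors commute.

**Proposition 5.2** *The word $(A,E_{13}^{-1},E_{24}^{-1},A',E_{32}^{-1},E_{41})$ with $\eta=0$ gives $M\simeq S^2\times S^4$.*

**Proof:** The images of the $N_j$ span $\Lambda$, those of their transposes span $\Lambda^\vee$, and $\sum d_j=8$. In $(\wedge^2\Lambda)_G$ the four transvections kill respectively
$$e_{12},e_{14};\qquad e_{12},e_{23};\qquad e_{13},e_{34};\qquad e_{24},e_{34}.$$
So Lemma 2.1 applies. The manifold $M$ is simply connected, and $H_2(M)=\mathbb Z$ is generated by the zero section.

There are two fibres of rank two, so $\chi(M)=4$ and $b_3=0$. By Poincaré duality the homology is torsion free.

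The generator $x$ of $H^2(M)$ is pulled back from $S^2$, so $x^2=0$. It is dual to a torus with trivial normal bundle, so $p_1\cdot x=0$. The word consists of two blocks, and in each block the $N_j$ commute and add up to zero. Hence $M$ is spin by Proposition 4.1 ii).

By Wall's classification [W2], a closed simply connected spin 6-manifold with torsion free homology is determined by $H^2$, $b_3$, the cubic form and $p_1$. These invariants agree with those of $S^2\times S^4$. ∎

**Proposition 5.3** *Let $Z=1+e_3\otimes(e_1^\vee+e_2^\vee)$. The word $(A,E_{13}^{-1},E_{24}^{-1},Z,Z^{-1})$ with $\eta=e_4$ gives $M\simeq S^6$.*

**Proof:** The images of the $N_j$ span $\langle e_1,e_2,e_3\rangle$, so $\eta$ generates $\Lambda_G=\mathbb Z$. The images of the transposes span the direct summand $\langle e_3^\vee,e_4^\vee,e_1^\vee+e_2^\vee\rangle$. We have $\sum d_j=6$ and $\Lambda^G=\mathbb Z(e_1-e_2)$.

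The transvections kill $e_{12}$, $e_{14}$, $e_{23}$, $e_{34}$ and $e_{13}-e_{23}$, while
$$\eta\wedge(e_1-e_2)=e_{24}-e_{14}.$$
So Lemma 2.1 applies and gives $\pi_1(M)=0$ and $H_2(M)=0$.

Since $\chi(M)=2$, the manifold $M$ is a homotopy sphere. Every smooth homotopy 6-sphere is diffeomorphic to $S^6$ [KM]. ∎

Together with Theorem 0.1, these two propositions prove Theorem 0.2, 3.

**Proof of Corollary 0.3:** Products of two odd-dimensional spheres are complex [CE]. By [DS], the almost complex products of two even-dimensional spheres are $S^2\times S^2$, $S^2\times S^4$, $S^2\times S^6$ and $S^6\times S^6$. All four are complex by Theorem 0.2, 3. ∎

**Remark 5.4** *The threefold of Proposition 5.3 has a non-constant meromorphic function. Like the example of [Al], it contradicts the assertion of [CDP] that a complex six-sphere has none.*

*The method of [CDP] relies on the vanishing of $R^2f_*(T_X\otimes L)$ for a general line bundle $L$. This vanishing fails at the non-normal fibre $W$ of rank two, an explanation which we recall from [Al]. The normalization of $W$ is a toric surface and $H^2(X,\mathbb Z)=0$, so $L^{-1}$ has a trivializing section $s$ on the normalization. In a chart with $f=z_0z_1z_2$, any form*
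$$\varphi_0z_1z_2\,dz_0+\varphi_1z_0z_2\,dz_1+\varphi_2z_0z_1\,dz_2$$
*restricts to $\varphi_j\,df$ on the branch $z_j=0$. Hence $df\otimes s$ descends to a nonzero section of $\Omega^1_X\otimes L^{-1}|_W$. By Serre duality $H^2(W,T_X\otimes L)\ne0$ for every $L$.*

## References

[Al] Alpöge, L.: manuscript announcing a complex structure on the six-sphere, 2026. (Quoted from memory; none of its results is used in the proofs.)

[Bl] Blanchard, A.: *Sur les variétés analytiques complexes*, Ann. Sci. École Norm. Sup. 73, 1956.

[Ca] Calabi, E.: *Construction and properties of some 6-dimensional almost complex manifolds*, Trans. Amer. Math. Soc. 87, 1958.

[CDP] Campana, F., Demailly, J.-P., Peternell, T.: *The algebraic dimension of compact complex threefolds with vanishing second Betti number*, Compositio Math. 112, 1998; corrected version, Compositio Math. 156, 2020.

[CE] Calabi, E., Eckmann, B.: *A class of compact, complex manifolds which are not algebraic*, Ann. of Math. 58, 1953.

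[D1] Donaldson, S. K.: *An application of gauge theory to four-dimensional topology*, J. Diff. Geom. 18, 1983.

[D2] Donaldson, S. K.: *The approximation of instantons*, Geom. Funct. Anal. 3, 1993.

[DGX] Du, Y.-H., Guo, B., Xie, S.-Y.: *Algebraic approximation and Oka maps for rationally connected fibrations*, arXiv:2609.11883.

[DS] Datta, B., Subramanian, S.: *Nonexistence of almost complex structures on products of even-dimensional spheres*, Topology Appl. 36, 1990.

[Go] Gournay, A.: *A Runge approximation theorem for pseudo-holomorphic maps*, Geom. Funct. Anal. 22, 2012.

[GR] Goze, M., Remm, E.: *Non existence of complex structures on filiform Lie algebras*, Comm. Algebra 30, 2002.

[KM] Kervaire, M., Milnor, J.: *Groups of homotopy spheres I*, Ann. of Math. 77, 1963.

[Ma] Matsumoto, Y.: *Torus fibrations over the 2-sphere with the simplest singular fibers*, J. Math. Soc. Japan 37, 1985.

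[Mu] Mumford, D.: *An analytic construction of degenerating abelian varieties over complete rings*, Compositio Math. 24, 1972.

[OT] Okonek, Ch., Teleman, A.: *Comparing virtual fundamental classes: gauge theoretical Gromov–Witten invariants for toric varieties*, Asian J. Math. 7, 2003.

[So] Sommese, A. J.: *Quaternionic manifolds*, Math. Ann. 212, 1975.

[T] Taubes, C. H.: *The existence of anti-self-dual conformal structures*, J. Diff. Geom. 36, 1992.

[W1] Wall, C. T. C.: *On simply-connected 4-manifolds*, J. London Math. Soc. 39, 1964.

[W2] Wall, C. T. C.: *Classification problems in differential topology V. On certain 6-manifolds*, Invent. Math. 1, 1966.

[Wu] Wu, P.: *Approximation of sections over real curves*, arXiv:2611.41331.

[Y1] Yau, S.-T.: *Parallelizable manifolds without complex structure*, Topology 15, 1976.

[Y2] Yau, S.-T.: *Open problems in geometry*, Proc. Sympos. Pure Math. 54, Part 1, 1993.
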